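# Metric Trees of Boundary Conditions and the Arnold Chord Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study holomorphic disks whose Lagrangian boundary condition runs around a metric tree of contactomorphisms. The edge lengths of the tree are moduli, and its trunk is steered by the disk itself. With these sources we prove the Arnold chord conjecture, for all contact forms and all closed Legendrians, on three classes of manifolds: cosphere bundles of manifolds homotopy equivalent to a compact homogeneous space, Brieskorn manifolds, and K-contact manifolds of dimension at most seven. On K-contact manifolds of higher dimension we prove it for Legendrians with spin universal cover. The length of the chord is bounded independently of the Legendrian.

# Introduction

## Background

Let $(Y,\xi)$ be a closed cooriented contact manifold with a contact form $\alpha$. A *chord* of a Legendrian $\Lambda\subset Y$ is a Reeb trajectory of positive length with both ends on $\Lambda$. The following problem goes back to Arnold [A].

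**Conjecture.** *Every closed Legendrian in $Y$ has a chord, for every contact form.*

Hutchings and Taubes [HT] proved it in dimension three. In higher dimensions, Mohnke [Mo] proved it for boundaries of subcritical Stein domains. After work of Cieliebak [Ci] and Ritter [R] on special Legendrians, Zhou [Z] extended Mohnke's theorem to exact fillings with vanishing symplectic cohomology.

When symplectic cohomology does not vanish, the results known to us restrict the Legendrian. Zhou [Z] treats aspherical Legendrians when the filling has a semi-dilation, and Legendrians with $\pi_2=0$ in certain cosphere bundles; see also Faisal and Li [FL] for area bounds in the aspherical case. Broćić, Cant and Shelukhin [BCS] treat conormal bundles. Bae, Kang and Kim [BKK] study the Floer homology of Legendrians in prequantization bundles.

We recall Mohnke's reduction, which we will use. Let $SY=(0,\infty)\times Y$ be the symplectization, with $\lambda=r\alpha$. The *periods* of a Lagrangian $K\subset SY$ are the integrals of $\lambda$ over loops in $K$. A Legendrian without chords produces closed Lagrangians, all in one compact subset of $SY$, whose least positive period is arbitrarily large. It is therefore enough to bound that period. In the subcritical case the bound comes from the displacement energy, which is not available in general.

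## Strategy

Suppose first that $Y$ has a positive loop of contactomorphisms. Move $K$ once backwards around the loop, and then once forwards. The resulting loop of Lagrangians is contractible, so Gromov's continuation method [G] fills it with a holomorphic disk, unless a bubble of small period appears. Halfway along, the boundary condition is $K$ again, and the disk can be cut there. The integral of $\lambda$ around the first half is nonnegative. It is the sum of a period of $K$ and a negative contribution from the backward motion. So $K$ has a positive period of bounded size.

Disks with moving boundary conditions were studied in [AS], and positive loops were related to Reeb dynamics in [AFM] and [CCD].

The cosphere bundle of a torus has no positive loop [CN]. It does have a closed manifold $N$ of contactomorphisms in which, at each point of $Y$, *some* direction is negative. We let the disk choose that direction, through a feedback equation modeled on the vortex equation [CGS]. Compact transitive groups were used in a related way by Guillermou and Vichery [GV] and Viterbo [V] to bound spectral norms.

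The difficulty is that the steered path ends at an uncontrolled point of $N$. To cut the disk, we must return from that point to the identity along a short path, and such a path cannot be chosen continuously over $N$. We overcome this with a device resembling Charest's source spaces [Ch] for the clusters of Cornea and Lalonde [CL]. A family of sources that would end at a wall is continued by letting the length of a metric edge vary, and all data are chosen coherently over the enlarged family. In [Ch] the edges are gradient lines in a Lagrangian. Here they are return paths in $N$, and each shrinks to length zero before it ceases to be defined.

## Overview

**Results.** A *transverse family* is a smooth family $(\varphi_g)_{g\in N}$ of coorientation preserving contactomorphisms of $Y$, indexed by a closed connected manifold $N$, with the following property: for each $y\in Y$, the pullback of $\alpha$ under $g\mapsto\varphi_g(y)$ vanishes nowhere on $N$. Positive loops are examples. So are actions of compact connected Lie groups with nowhere vanishing moment map.

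Let $W$ be a strong filling of $Y$. We call a closed manifold *admissible* if $W$ is semipositive or if the universal cover of the manifold is spin. Exact fillings are semipositive, so for them this is no restriction.

**Theorem A.** *Suppose that $Y$ has a strong filling and a transverse family. For every contact form there is $T>0$ such that every closed admissible Legendrian has a chord of length at most $T$.*

**Theorem B.** *Under the same hypotheses, for every compact $\Omega\subset SY$ there is $C>0$ such that every closed admissible Lagrangian in $\Omega$ has a period in $(0,C]$.*

**Corollary C.** *The chord conjecture holds, for all contact forms and all closed Legendrians, on:*

1. *$S^*Q$, when the closed manifold $Q$ is homotopy equivalent to a homogeneous space or biquotient of a compact Lie group, or to a closed flat manifold;*
2. *Liouville fillable manifolds with a positive loop of contactomorphisms, including the links of weighted homogeneous isolated complete intersection singularities;*
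3. *K-contact manifolds of dimension at most seven.*

*On K-contact manifolds of any dimension, and so on all prequantization bundles, it holds for Legendrians with spin universal cover.*

We do not prove the conjecture for arbitrary contact manifolds. The spin hypothesis appears because general sphere bubbles are handled with rational coefficients.

**Source spaces.** Chapter 1 constructs the trees and the boundary conditions they carry.

**Trajectories.** Chapter 2 introduces the feedback equation and deduces Theorem B from the existence of one solution.

**Regularity.** Chapter 3 proves that a solution exists. The semipositive case uses only classical transversality, and it suffices for parts 1 and 2 of the corollary.

**Chords.** Chapter 4 proves Theorem A and Corollary C.

# 1. Source spaces

We first fix the data that depend only on $\Omega$, and then the source attached to a given Lagrangian.

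## 1.1 Geometric setting

Let $\dim Y=2n-1$. After rescaling the symplectic form $\omega$ of the filling, we may assume that its completion $\widehat W$ has the end $\{r\ge1\}\subset SY$, on which $\omega=d\lambda$. Fix a compatible almost complex structure $J$ that is cylindrical on this end. This means that $J$ is invariant under scaling, preserves $\xi$, and sends $r\partial_r$ to the Reeb field.

Choose a smooth function $\beta$ with $\beta(r)=0$ for $r\le1$, $\beta(r)=r$ for $r\ge2$, and $0\le\beta'\le3$. Then $\lambda'=\beta(r)\alpha$ is a one-form on all of $\widehat W$.

**Lemma 1.1.** *Let $u$ be a $J$-holomorphic map from a compact connected surface whose piecewise smooth, nonempty boundary is sent into $\{2<r\le\rho\}$. Then $u$ lies in $\{r\le\rho\}$, and*
$$0\le\int_{\partial}u^*\lambda\le3\int u^*\omega .$$
*The first inequality is strict if $u$ is nonconstant. Nonconstant $J$-spheres lie in $\{r\le2\}$.*

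*Proof.* On the end, $dr\wedge\alpha$ and $d\alpha$ are nonnegative on complex lines. Hence $0\le d\lambda'\le3\omega$ on complex lines, and $d\lambda'=\omega$ for $r\ge2$. Stokes' theorem gives the inequalities. A nonconstant curve has positive area on every open set, which gives strictness and the statement on spheres. Finally, $\log r\circ u$ is subharmonic on the end. ∎

Choose $o\in N$ and replace $\varphi_g$ by $\varphi_g\circ\varphi_o^{-1}$, so that $\varphi_o=\mathrm{id}$. Let $\Phi_g$ be the lift of $\varphi_g$ to $SY$ that preserves $\lambda$. For the map $\Phi:N\times SY\to SY$ we can write
$$\Phi^*\lambda=\lambda+\mu,\qquad \mu(g,x)\in T_g^*N. \tag{1.1}$$
Transversality of the family says exactly that $\mu$ never vanishes.

Scaling $r$ multiplies all periods by a constant. So we may assume that $\Phi(N\times\Omega)\subset\{3\le r\le\rho\}$ for some $\rho$. Choose a metric on $N$ and $c>0$ with
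$$c\le|\mu|\le1\quad\text{on }N\times\Omega. \tag{1.2}$$

Using local orthonormal frames and a partition of unity, choose vector fields $X_1,\dots,X_d$ on $N$ with $\sum_i\eta(X_i)^2=|\eta|^2$ for every covector $\eta$. Then $|\sum_i a_iX_i|\le|a|$ for all $a\in\mathbb R^d$.

## 1.2 Metric trees in $N$

Cover $N$ by open balls $U_1,\dots,U_k$, with $o$ lying only in $U_1$. Choose smooth maps $\sigma_j:U_j\times[0,1]\to N$ such that
$$\sigma_j(g,0)=g,\qquad \sigma_j(g,1)=o,\qquad \sigma_1(o,t)=o .$$
Choose smooth functions $\chi_j:N\to[0,1]$, compactly supported in $U_j$, with $\max_j\chi_j\equiv1$. Let $D$ bound the lengths of the paths $\sigma_j(g,\cdot)$ for $g\in\operatorname{supp}\chi_j$. Set
$$R=\frac{2kD+3}{c^2},\qquad L=4R+2kD,\qquad C=4L+1. \tag{1.3}$$

For $b\in[0,1]^k$, let $\mathcal T_b$ be the metric tree made of a trunk $[0,R]$ and $k$ edges $[0,b_j]$, each attached by its origin to the end $R$ of the trunk.

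**Definition 1.2.** A *control* is a function $a\in C_c^\infty((0,R),\mathbb R^d)$ whose $L^2$ norm satisfies $\|a\|\le2\sqrt R$. It determines a path $g_a:[0,R]\to N$ by
$$\dot g_a=\sum_i a_iX_i(g_a),\qquad g_a(0)=o.$$
Put $g=g_a(R)$ and $b_j=\chi_j(g)$. The *tree of $a$* is the map $\mathcal T_b\to N$ given by $g_a$ on the trunk and by $\sigma_j(g,\cdot)$ on the $j$th edge.

If $g\notin U_j$, the $j$th edge has length zero, so the definition makes sense. At least one edge has length one, and its tip is sent to $o$.

## 1.3 Coherent boundary data

Let $K\subset\Omega$ be a closed connected admissible Lagrangian, with a base point $x_0$. If $K$ has a period in $(0,3L]$, the conclusion of Theorem B holds. Until the end of Chapter 3 we therefore assume:

$$K\text{ has no period in }(0,3L]. \tag{1.4}$$

We measure lengths in $\widehat W$ with $\omega(\cdot,J\cdot)$. By compactness of $K$ there is $\delta>0$ with the following property. Every path of length at most $\delta$ with ends on $K$ stays in $\{r>2\}$, and its ends can be joined by a path in $K$, so that $|\int\lambda|\le\frac12$ along each of the two paths.

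Put $\ell=L/\delta^2$ and $S=2R+k(\ell+2)$. Let $\Sigma\subset\mathbb C=\{s+it\}$ be a compact convex domain with smooth boundary such that
$$\Sigma\cap\{0\le s\le S\}=[0,S]\times[0,1].$$
Fix a point $z_0\in\partial\Sigma$ with $s<0$.

**Definition 1.3.** For a control $a$, define $\gamma_a:\partial\Sigma\to N$ by wrapping the lower side $[0,S]\times\{0\}$ around the tree of $a$, as follows.

1. On $[0,R]$, follow the trunk $g_a$.
2. For $j=1,\dots,k$ in turn, run out along the $j$th edge in unit time, rest at its tip for time $\ell$, and return in unit time.
3. Follow the trunk back to $o$.

On the rest of $\partial\Sigma$, put $\gamma_a=o$. The rectangle above the $j$th resting interval is the *$j$th neck*.

In step 2 the edge is parametrized as $\sigma_j(g,\chi_j(g)\kappa(\cdot))$, for a fixed monotone step function $\kappa$ that is constant near $0$ and $1$. Thus $\Sigma$ is a chain of $k+1$ disks joined by long necks, with one neck at each leaf of the tree.

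**Lemma 1.4.** *The loop $\gamma_a$ is smooth, depends smoothly on $a$, and has length at most $L$. The loop $\gamma_0$ is constant. For every $a$ there is a neck on both sides of which $\gamma_a=o$.*

*Proof.* The expression $\sigma_j(g,\chi_j(g)\kappa)$ equals $g$ outside $\operatorname{supp}\chi_j$, so it extends smoothly to all $g\in N$. The trunk has image of length at most $\sqrt R\,\|a\|\le2R$, and each edge has image of length at most $D$. The other two claims follow from the choices of $\sigma_1$ and of the $\chi_j$. ∎

# 2. Trajectories with feedback

We now consider holomorphic maps from these sources, and let each map determine its own control.

## 2.1 Trajectories

**Definition 2.1.** A *trajectory* is a pair $(a,u)$. Here $a$ is a control, and $u$ is a stable $J$-holomorphic map to $\widehat W$ whose domain is the parametrized disk $\Sigma$ with trees of spheres attached at interior points. We require:

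1. $u(z)=\Phi_{\gamma_a(z)}(x(z))$ on $\partial\Sigma$, where $x$ is a contractible loop in $K$ with $x(z_0)=x_0$;
2. the class of $u$ in $H_2(\widehat W,\{r\ge2\})$ is zero;
3. the total Maslov index of $u$ is zero.

Its *momentum* $m=m(a,u)\in L^2([0,R],\mathbb R^d)$ is given by $m_i(s)=\mu(g_a(s),x(s))(X_i)$.

By (1.2),
$$c^2R\le\|m\|^2\le R. \tag{2.1}$$
Condition 2 gives $\int u^*\omega=\int_{\partial\Sigma}u^*\lambda$, and condition 1 gives $\int x^*\lambda=0$. By (1.1) and Lemma 1.4,
$$\int u^*\omega=\int_{\partial\Sigma}\mu(\gamma_a,x)(d\gamma_a)\le L. \tag{2.2}$$

**Lemma 2.2.** *There is a finite-dimensional subspace $E\subset C_c^\infty((0,R),\mathbb R^d)$ whose $L^2$-orthogonal projection $\Pi$ satisfies $\|m-\Pi m\|\le1$ for every trajectory.*

*Proof.* Choose a smooth compactly supported map $\widehat m:N\times\widehat W\to\mathbb R^d$ with $\widehat m_i(g,\Phi_g(x))=\mu(g,x)(X_i)$ for $x\in\Omega$. Then $m$ is the boundary trace of the function
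$$(s,t)\longmapsto\widehat m(g_a(s),u(s,t))$$
on $[0,R]\times[0,1]$. By (2.2) and the bound on $\|a\|$, these functions are uniformly bounded in $W^{1,2}$. The trace map from $W^{1,2}$ to $L^2$ is compact, so the momenta form a precompact subset of $L^2$. Since $C_c^\infty$ is dense in $L^2$, a suitable $E$ exists. ∎

Fix $E$, and let $\mathcal Z$ be the space of trajectories with $a\in E$, with the Gromov topology.

**Lemma 2.3.** *The space $\mathcal Z$ is compact, and the momentum is continuous on it. The only trajectory with $a=0$ is the constant map to $x_0$, and its linearized operator is an isomorphism.*

*Proof.* The images lie in $\{r\le\rho\}$ and the areas are at most $L$, so Gromov compactness applies. A nonconstant disk bubble would have boundary on some $\Phi_g(K)$. By Lemma 1.1 it would give a period in $(0,3L]$, contrary to (1.4). Nonconstant spheres do not meet $\{r\ge3\}$. Hence nothing bubbles at the boundary, and convergence is smooth there.

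If $a=0$, the area vanishes by (2.2), so $u$ is constant. Its linearized operator is $\bar\partial$ on maps $(\Sigma,\partial\Sigma)\to(\mathbb C^n,\mathbb R^n)$ that vanish at $z_0$. This is an isomorphism. ∎

## 2.2 The feedback equation

The next statement is proved in Chapter 3.

**Proposition 2.4.** *There is $(a,u)\in\mathcal Z$ with $a=-\Pi m(a,u)$.*

*Proof of Theorem B.* Take such a trajectory. Along the trunk, Lemma 2.2 and (2.1) give
$$\int_0^R\mu(\dot g_a)\,ds=\langle a,m\rangle=-\|\Pi m\|^2\le-c^2R+1. \tag{2.3}$$

By Lemma 1.4 there is a neck both of whose sides are mapped to $K$. The integral of $|\partial_tu|^2$ over it is at most $L$. So it contains a vertical segment $\{s_*\}\times[0,1]$ whose image has length at most $\sqrt{L/\ell}=\delta$.

Let $\Sigma'=\Sigma\cap\{s\le s_*\}$, and put
$$I=\int_{\partial\Sigma'}u^*\lambda,\qquad B=\int_0^{s_*}\mu(\dot\gamma_a)\,ds,$$
where the second integral is taken along the lower side. Lemma 1.1, applied to $u|_{\Sigma'}$, gives $0\le I\le3L$. The edges contribute at most $2kD$ to $B$, so (2.3) and (1.3) give
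$$-L\le B\le-c^2R+1+2kD=-2.$$

The path $x|_{\partial\Sigma\cap\Sigma'}$ has the same ends as the image of the vertical segment. Close it up in $K$ as in the definition of $\delta$, and let $P$ be the period of the resulting loop. By (1.1), $|I-B-P|\le1$. Therefore
$$1\le P\le4L+1=C.$$
The constant $C$ was fixed before $K$ was chosen. ∎

# 3. Regularity and existence

We prove Proposition 2.4 by continuation in the equation
$$a+\tau\,\Pi m(a,u)=0,\qquad\tau\in[0,1]. \tag{3.1}$$
By (2.1), its solutions have $\|a\|\le\sqrt R$, so they stay away from the boundary of the ball of controls. At $\tau=0$ there is exactly one solution, and it is regular, by Lemma 2.3.

An *inhomogeneous term* is a one-form $\nu$ on $\Sigma$, supported in the interior, with values in vector fields on $\widehat W$. In perturbed problems we only consider maps into $\{r\le\rho+1\}$.

## 3.1 Semipositive fillings

Every nonconstant sphere meets $\{r<1\}$, because $\omega$ is exact on the end. We may assume that $J$ was chosen generically in that region. Then simple spheres are regular and all $J$-spheres have $c_1\ge0$. Those with $c_1=0$ sweep out a countable union of images of $(2n-4)$-manifolds [MS, Chapters 3 and 6].

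Suppose that (3.1) has no solution at $\tau=1$. Replace the equation on $\Sigma$ by $(du+\nu)^{0,1}=0$, and the right side of (3.1) by a vector $a_0\in E$.

As $(\nu,a_0)\to0$, stable solutions accumulate only at unperturbed ones. Hence, for small $(\nu,a_0)$, they have no boundary bubbles and form a compact space on which $r<\rho+1$ and $\|a\|<2\sqrt R$. There is one solution at $\tau=0$ and none at $\tau=1$.

Choose $(\nu,a_0)$ generically, and drop conditions 2 and 3 of Definition 2.1 for a moment. The solutions without spheres and of Maslov index $i$ form a manifold of dimension $1+i$. Evaluation at a variable interior point is transverse to the simple spheres.

The disk component of a solution with spheres belongs to such a manifold, with $i=-2\sum c_1$. So all its spheres have $c_1=0$, and $i=0$. But a three-dimensional family of points misses a set of codimension four. Thus no spheres occur.

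The solution space is then a compact one-manifold with exactly one boundary point, which is impossible. This proves Proposition 2.4 when $W$ is semipositive. ∎

## 3.2 Thickening for a general filling

Now suppose that the universal cover of $K$ is spin. We regularize $\mathcal Z$ by letting the almost complex structure depend on holomorphic sections of a positive line bundle. Such sections were used as obstruction spaces by Abouzaid, McLean and Smith [AMS]. The version below needs no framing of the curves.

We use two standard facts.

**(G)** Stable holomorphic disks of bounded area, in a compact tamed almost complex manifold and with a compact family of totally real boundary conditions, form a compact metrizable space ([MS, Chapters 4 and 5], [FZ]). Domain-dependent data are covered by passing to graphs.

**(O)** For stable maps with only interior nodes, surjectivity of the linearized operator, acting on vector fields that match at the nodes, is an open condition in the Gromov topology. This is the linear part of the gluing theorem ([MS, §10.5], [P, Appendix B]).

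Since $\mathcal Z$ is compact, some integer $b$ bounds both the number of nodes of its elements and the covering multiplicities of their spheres. Only finitely many classes of nonconstant spheres occur, and the class
$$[\omega-d\lambda']\in H^2(\widehat W,\{r\ge2\};\mathbb R)$$
is positive on all of them. Approximate it by a rational class and take a multiple. This gives a Hermitian line bundle $\mathcal L\to\widehat W$ with unitary connection, flatly trivialized over $\{r\ge2\}$, that has degree at least $2b$ on each of these spheres.

Let $\theta$ be a positive angular coordinate on $\partial\Sigma$. Give $u^*\mathcal L$ the boundary condition $e^{iq\theta}\mathbb R$. Choose $q>0$ so large that this pair has nonnegative Maslov index on the disk component of every element of $\mathcal Z$.

Then $\bar\partial$ on $u^*\mathcal L$ is onto. Indeed, one solves the equation on the disk first, and then on successive spheres with a prescribed value at one node. By condition 2 of Definition 2.1, the kernel has real dimension $2q+1$.

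**Definition 3.1.** A *thickening datum* consists of:

- a bundle $V=\mathcal L^{\oplus2p}$;
- a real linear bundle map $\Psi$ from $V$ to the $J$-antilinear endomorphisms of $T\widehat W$;
- a finite-dimensional normed space $\mathcal P$ of inhomogeneous terms.

For $v\in V$ put $J_v=J\exp\Psi(v)$, which is again a complex structure. A *thickened trajectory* is a tuple $(a,\nu,u,v)$. Here $a\in E$ is a control, $\nu\in\mathcal P$, the map $u$ satisfies conditions 1–3 of Definition 2.1, and $v$ is a section of $u^*V$ with the boundary condition above. The equations are
$$(du+\nu)^{0,1}_{J_v}=0,\qquad\bar\partial v=0,$$
with $\nu$ omitted on the spheres.

Thus $(u,v)$ is a stable pseudoholomorphic map to the total space of $V$. At a point of $\mathcal Z$, where $\nu=0$ and $v=0$, the linearization with $a$ fixed is
$$(\eta,w,\nu)\longmapsto\Big(D_u\eta+\tfrac12J\Psi(w)\,du\circ j+\nu^{0,1},\ \bar\partial w\Big),\qquad\eta(z_0)=0. \tag{3.2}$$

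**Lemma 3.2.** *There is a thickening datum for which (3.2) is onto at every point of $\mathcal Z$.*

*Proof.* Adding summands to $V$ or enlarging $\mathcal P$ preserves surjectivity. By (O) and compactness, it suffices to treat one trajectory. The second component of (3.2) is onto, so we need only show that the first is onto when $w$ is holomorphic.

On the disk, finitely many inhomogeneous terms span the cokernel. On a constant sphere, $D_u$ is onto with a prescribed value at one point.

Let $F$ be a nonconstant sphere component. Let $\zeta\ne0$ annihilate the image under $D_u$ of the vector fields on $F$ that vanish at the node nearest the disk. Away from that node, $\zeta$ solves the adjoint equation. It is therefore smooth there, and nonzero on a dense open set.

Since $u|_F$ covers a simple sphere at most $b$ times, we can choose $z_1\in F$ with $\zeta(z_1)\ne0$ whose fibre under $u|_F$ has the following properties. It has at most $b$ points, it contains no node, and $u$ is an immersion at each of its points.

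As $\deg u^*\mathcal L|_F\ge2b$, there is a holomorphic section $w$ that vanishes at all nodes of $F$ and at the other points of this fibre, but not at $z_1$. Extend $w$ by zero to the other components.

Choose $\Psi$ at the point $u(z_1)$ so that
$$\langle\zeta,J\Psi(w)\,du\circ j\rangle(z_1)>0.$$
Extend $\Psi$ smoothly and multiply it by a bump function of radius $\epsilon$ about $u(z_1)$. The sheet through $z_1$ contributes at least a positive constant times $\epsilon^2$ to the pairing with $\zeta$. The other sheets contribute $O(\epsilon^3)$. So the pairing is nonzero for small $\epsilon$.

Hence finitely many summands suffice to span the cokernel on $F$ by sections supported on $F$. We can now solve (3.2) one component at a time, moving outward from the disk. ∎

Fix such a datum. Let $\overline{\mathfrak M}$ be the space of thickened trajectories with $|\nu|\le\varepsilon$ and $\sup|v|\le\varepsilon$. Let $\mathfrak M$ be the open subset where these two inequalities and $\|a\|\le2\sqrt R$ are strict. Let $\mathfrak M^\circ\subset\mathfrak M$ be the open subset without spheres. Put
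$$h=p(2q+1),\qquad e=\dim E+\dim\mathcal P+2h.$$

**Lemma 3.3.** *For small $\varepsilon$, the space $\overline{\mathfrak M}$ is compact, and $\mathfrak M^\circ$ is an orientable $e$-manifold. The complement $\mathfrak M\setminus\mathfrak M^\circ$ has covering dimension at most $e-2$.*

*Proof.* Near the zero section of $V$, the form $\omega+\frac12d\langle iv,\nabla v\rangle$ tames the almost complex structure. The area of $(u,v)$ is at most $L+\pi q\varepsilon^2$, so (G) applies.

As $\varepsilon\to0$, stable solutions accumulate only at $\mathcal Z$. For small $\varepsilon$ they therefore have no boundary bubbles and lie in $\{r<\rho+1\}$. By (O), their linearized operators are onto, and so is $\bar\partial$ on $u^*V$.

The index of $D_u$ with the constraint at $z_0$ is zero, and the index of $\bar\partial$ on $u^*V$ is $2h$. By the implicit function theorem, each stratum with $f$ nodes is an orbifold of dimension $e-2f$. There are finitely many strata, which gives the dimension statements.

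It remains to orient $\mathfrak M^\circ$. A stable trivialization of the real boundary bundle orients the determinant line of a Cauchy–Riemann operator on a disk [FOOO, §8.1]. The boundary bundle for $v$ is fixed. The one for $u$ is identified with $x^*TK$ by $d\Phi$. Being contractible and based, the loop $x$ lifts canonically to the universal cover of $K$. A spin structure there gives the required trivialization up to homotopy, continuously in $x$. ∎

## 3.3 The Euler number

We use Čech cohomology with rational coefficients. By Lemma 3.3, there is an integration map
$$\int:H^e_c(\mathfrak M)\cong H^e_c(\mathfrak M^\circ)\longrightarrow\mathbb Q .$$

Over a point of $\overline{\mathfrak M}$, let $O$ be the kernel of $\bar\partial$ on $u^*V$, with the supremum norm. Grouping the $2p$ summands in pairs makes $O$ a complex vector space of dimension $h$. The finite automorphism group $\Gamma$ of the point acts on it complex linearly.

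Let $\mathcal D\to\overline{\mathfrak M}$ be the space of isomorphism classes of points together with a vector $w\in O$ of norm at most $\varepsilon$. It is compact, by (G) applied to $V\oplus V$.

**Lemma 3.4.** *For $0<\delta'\le\varepsilon$ there are compatible Thom classes in $H^{2h}(\mathcal D,\{\|w\|\ge\delta'\})$ that restrict to the complex orientation class on every $O$.*

*Proof.* Let $\pi$ be the projection from $\{\|w\|<\delta'\}$ to $\overline{\mathfrak M}$. Its fibres are quotients of open convex sets in $O$ by $\Gamma$. By proper base change, $R^i\pi_!\mathbb Q$ vanishes for $i\ne2h$ and has stalks $\mathbb Q$ for $i=2h$. By the Leray spectral sequence, it suffices to show that the orientation classes form a continuous section of this sheaf.

Compactify the fibres to $\mathbb P(O\oplus\mathbb C)/\Gamma$. To do so, divide the space of pairs $(w,\zeta)\in O\oplus\mathbb C$ with $\max(\|w\|,|\zeta|)=\delta'$ by the circle. This action has finite stabilizers, so it has a rational Euler class. Up to a universal sign, the $h$th power of that class is the required section. ∎

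*Proof of Proposition 2.4.* The momentum is defined for thickened trajectories by the same formula. It is continuous and satisfies $\|m\|\le\sqrt R$. Consider the sections
$$s_\tau=(v,\ \nu,\ a+\tau\,\Pi m)\in O\oplus\mathcal P\oplus E,\qquad\tau\in[0,1].$$
Their zeros are exactly the solutions of (3.1) in $\mathcal Z$, and they do not vanish on $\overline{\mathfrak M}\setminus\mathfrak M$.

Pull back by $s_\tau$ the product of the Thom classes of $O$ and of $\mathcal P\oplus E$. This gives a class in $H_c^e(\mathfrak M)$ that is independent of $\tau$. By taking $\delta'$ small, we see that it comes from the compactly supported cohomology of any neighborhood of $s_\tau^{-1}(0)$.

By Lemma 2.3, $s_0$ has a single zero, which lies in $\mathfrak M^\circ$ and is transverse. So the class has integral $\pm1$. It follows that $s_1$ has a zero. ∎

# 4. Reeb chords

## 4.1 Proof of Theorem A

We follow Mohnke [Mo]. Let $C$ be the constant of Theorem B for $\Omega=[1,2]\times Y$, and let $\psi_t$ be the Reeb flow. Suppose that a closed connected admissible Legendrian $\Lambda$ has no chord of length at most $T$. Then
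$$\Lambda\times[1,2]\times[0,T]\longrightarrow\Omega,\qquad(y,r,t)\longmapsto(r,\psi_t(y))$$
is an embedding, and it pulls $\lambda$ back to $r\,dt$.

Take an embedded circle in $[1,2]\times[0,T]$ that encloses area $T/2$. Its product with $\Lambda$ is a closed admissible Lagrangian in $\Omega$, with period group $\frac T2\mathbb Z$. Theorem B gives $T\le2C$. Hence every closed admissible Legendrian has a chord of length at most $2C+1$. ∎

## 4.2 Cosphere bundles

Say that a closed manifold $Q$ has *bounded periods* if the conclusion of Theorem B holds for all closed Lagrangians in $T^*Q\setminus Q$. By §4.1, this implies the chord conjecture for $S^*Q$.

**Lemma 4.1.** *If a compact connected Lie group $G$ acts transitively on $X$, and $f:X\to Q$ is a surjective submersion, then $Q$ has bounded periods.*

*Proof.* The lifted action of $G$ on $S^*X$ is a transverse family, since no nonzero covector annihilates all the generating vector fields. The disk cotangent bundle is an exact filling. So $X$ has bounded periods, by Theorem B.

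Given a closed Lagrangian $K\subset T^*Q\setminus Q$, put
$$\widetilde K=\{(x,df_x^*p):(f(x),p)\in K\}\subset T^*X\setminus X .$$
This is a closed embedded submanifold of dimension $\dim X$, and the Liouville form on it is pulled back from $K$. It is thus Lagrangian, and its periods are periods of $K$. If $K$ ranges over the Lagrangians in a compact set, then $\widetilde K$ stays in a compact set. ∎

## 4.3 Proof of Corollary C

**Part 1.** Let $Q$ be homotopy equivalent to a homogeneous space, biquotient or flat manifold $Q_0$. In each case there is a surjective submersion $G\to Q_0$ from a compact connected Lie group; for a flat manifold, $G$ is a torus.

We use Mazur's stabilization argument [Ma]. The equivalence $Q\times S^1\to Q_0\times S^1$ is simple [KS]. For large $l$ it is homotopic to an embedding into the interior of $Q_0\times S^1\times D^l$, and the complement of a tubular neighborhood is an $s$-cobordism. Therefore $Q_0\times S^1\times S^{l-1}$ is diffeomorphic to a sphere bundle over $Q\times S^1$. The homogeneous space $G\times S^1\times S^{l-1}$ thus submerses onto $Q$, and Lemma 4.1 applies.

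**Part 2.** A positive loop is a transverse family and a Liouville filling is semipositive, so Theorem A applies. The link of a weighted homogeneous isolated complete intersection singularity is filled by its Milnor fibre, and the weighted circle action is a positive loop.

**Part 3 and the last statement.** The closure of the Reeb flow of a K-contact form is a torus of contactomorphisms. A circle in this torus with generator close to the Reeb field is a positive loop. It presents $Y$ as the prequantization of a symplectic orbifold, so $Y$ is strongly fillable by the theorem of Niederkrüger and Pasquotto [NP]. Theorem A then applies to every Legendrian with spin universal cover. If $\dim Y\le7$ this includes every Legendrian, because simply connected manifolds of dimension at most three are spin. ∎

# References

[A] V. I. Arnold, *First steps in symplectic topology*, Russian Math. Surveys 41 (1986).

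[AFM] P. Albers, U. Fuchs, W. Merry, *Orderability and the Weinstein conjecture*, Compos. Math. 151 (2015).

[AMS] M. Abouzaid, M. McLean, I. Smith, *Complex cobordism, Hamiltonian loops and global Kuranishi charts*, arXiv:2110.14320.

[AS] M. Akveld, D. Salamon, *Loops of Lagrangian submanifolds and pseudoholomorphic discs*, Geom. Funct. Anal. 11 (2001).

[BCS] F. Broćić, D. Cant, E. Shelukhin, *The chord conjecture for conormal bundles*, preprint (2024).

[BKK] H. Bae, J. Kang, S. Kim, *Rabinowitz Floer homology for Legendrian submanifolds in prequantization bundles*, arXiv:2606.31674.

[CCD] B. Chantraine, V. Colin, G. Dimitroglou Rizell, *Positive Legendrian isotopies and Floer theory*, Ann. Inst. Fourier 69 (2019).

[CGS] K. Cieliebak, A. R. Gaio, D. Salamon, *J-holomorphic curves, moment maps, and invariants of Hamiltonian group actions*, Int. Math. Res. Not. (2000).

[Ch] F. Charest, *Source spaces and perturbations for cluster complexes*, arXiv:1212.2923.

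[Ci] K. Cieliebak, *Handle attaching in symplectic homology and the chord conjecture*, J. Eur. Math. Soc. 4 (2002).

[CL] O. Cornea, F. Lalonde, *Cluster homology*, arXiv:math/0508345.

[CN] V. Chernov, S. Nemirovski, *Non-negative Legendrian isotopy in $ST^\ast M$*, Geom. Topol. 14 (2010).

[FL] S. Faisal, Y. Li, *Lagrangian capacity and chain level string topology*, arXiv:2606.20051.

[FOOO] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Lagrangian Intersection Floer Theory: Anomaly and Obstruction*, AMS/IP, 2009.

[FZ] U. Frauenfelder, K. Zehmisch, *Gromov compactness for holomorphic discs with totally real boundary conditions*, J. Fixed Point Theory Appl. 17 (2015).

[G] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[GV] S. Guillermou, N. Vichery, *Viterbo's spectral bound conjecture for homogeneous spaces*, preprint (2022).

[HT] M. Hutchings, C. H. Taubes, *Proof of the Arnold chord conjecture in three dimensions*, I: Math. Res. Lett. 18 (2011); II: Geom. Topol. 17 (2013).

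[KS] K. W. Kwun, R. H. Szczarba, *Product and sum theorems for Whitehead torsion*, Ann. of Math. 82 (1965).

[Ma] B. Mazur, *Stable equivalence of differentiable manifolds*, Bull. Amer. Math. Soc. 67 (1961).

[Mo] K. Mohnke, *Holomorphic disks and the chord conjecture*, Ann. of Math. 154 (2001).

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[NP] K. Niederkrüger, F. Pasquotto, *Resolution of symplectic cyclic orbifold singularities*, J. Symplectic Geom. 7 (2009).

[P] J. Pardon, *An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves*, Geom. Topol. 20 (2016).

[R] A. Ritter, *Topological quantum field theory structure on symplectic cohomology*, J. Topol. 6 (2013).

[V] C. Viterbo, *Inverse reduction inequalities for spectral numbers and applications*, preprint (2022).

[Z] Z. Zhou, *On the minimal symplectic area of Lagrangians*, J. Symplectic Geom. 20 (2022).
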